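\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\vv}[1]{\mathbf{#1}}

\title{Perfect power values of quadratic polynomials and the Lebesgue--Nagell equation on average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $n_0$ such that almost all quadratic polynomials in $\Z[x]$ take no $n$-th power value with $n\ge n_0$. For $n_0=n_0(\varepsilon)$ there are $O(H^{17/8+\varepsilon})$ exceptions among the roughly $8H^3$ polynomials of height at most $H$. We also show that, for almost all $D$, every solution of $a^2-D=b^n$ with $|b|>1$ has $n\le |D|^{1/16+\varepsilon}$. No restriction is placed on the size of the solutions. The proof avoids linear forms in logarithms and shows instead that solutions of different equations repel one another.
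\end{abstract}

\section{Introduction}

This paper is about the size of the exponent $n$ in the generalised Lebesgue--Nagell equation
\begin{equation}\label{eq:main}
a^2-D=c\,b^n,
\end{equation}
in which $c,D$ are nonzero integers and $a,b,n$ are unknown. The case $c=1$ is the Lebesgue--Nagell equation proper. Completing the square reduces $f(x)=y^n$ to \eqref{eq:main} for every separable quadratic $f\in\Z[x]$.

Schinzel and Tijdeman \cite{ST} proved that, when $|b|>1$, the exponent is bounded in terms of $c$ and $D$. Many individual equations have since been solved. For $c=1$ these include $-100\le D<0$, by Bugeaud, Mignotte and Siksek \cite{BMS}, and $D=2,3,5$, by Lombardo \cite{Lo}; see \cite{BS} for more. The exponents that occur in these examples are very small, whereas the general bounds grow like a power of $|D|$. We show that, for almost all quadratic polynomials, the bound can be taken independent of the polynomial.

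\begin{theorem}\label{thm:quadratic}
For every $\varepsilon>0$ there is an effectively computable $n_0$ with the following property. Among the quadratic polynomials $f\in\Z[x]$ with coefficients of absolute value at most $H$, only $O_\varepsilon(H^{17/8+\varepsilon})$ are such that $f(x)=y^n$ has a solution in integers $x,y,n$ with $n\ge n_0$.
\end{theorem}

There are about $8H^3$ polynomials in all. Those with $f(0)=2^{n_0}$ show that $17/8$ cannot be lowered below $2$.

The equations with $c=1$ form a thinner family, for which we obtain the following. For a nonsquare integer $D$, let $n(D)$ be the largest $n\ge1$ such that $a^2-D=b^n$ is soluble with $|b|>1$.

\begin{theorem}\label{thm:LN}
For every $\varepsilon>0$ we have
\[
\sum_{|D|\le M,\ D\text{ nonsquare}} n(D)\ll_\varepsilon M^{17/16+\varepsilon}.
\]
In particular, $n(D)\le |D|^{1/16+\varepsilon}$ for all $D$ outside a set of density zero.
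\end{theorem}

Both results follow from a count of the solutions of \eqref{eq:main} that are large compared with the coefficients. Given $M$ and $\kappa$, we call an integer solution $(a,b,c,D,n)$ of \eqref{eq:main} \emph{large} if
\[
D\text{ is not a square},\qquad |c|,|D|\le M,\qquad n\ge\kappa,\qquad a\ge M^\kappa .
\]

\begin{theorem}\label{thm:count}
For every $\varepsilon>0$ there is an effectively computable $\kappa$ such that the following holds for all sufficiently large $M$. If $\cS$ is a set of large solutions with pairwise distinct pairs $(a,D)$, then
\[
\sum_{\cS}\frac{n}{\sqrt{|D|}}\le M^{9/16+\varepsilon}.
\]
\end{theorem}

Two limitations should be noted. We have not computed $n_0$, and Theorem~\ref{thm:quadratic} says nothing about smaller exponents. We also do not prove that $n(D)$ is bounded for almost all $D$. That would follow if $9/16$ could be replaced by a number below $1/2$.

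We now outline the proof. A large solution gives a number
\[
u=\frac{a+\sqrt D}{a-\sqrt D}
\]
which is very close to $1$ and generates, up to a small factor, the $n$-th power of an ideal. The classical approach makes this ideal principal and arrives at a linear form in logarithms, at the price of the class number and the regulator. We only apply Minkowski's theorem to the powers of the ideal. This produces $\gg n$ algebraic numbers
\[
x=\frac{A}{\sqrt m}\,u^{j/n},\qquad A\in\Q(\sqrt D),\quad m=A\bar A,\quad |A|,|\bar A|\ll M^{1/4}.
\]
The main point is that numbers $x$ with the same $m$ cannot cluster at scale $M^{-9/16-\varepsilon}$, even when they come from different fields, different exponents, and solutions of unrelated sizes. Theorem~\ref{thm:count} follows by counting intervals of that length.

To exclude a cluster of $r$ numbers we use an auxiliary polynomial in $2r$ variables, evaluated at the numbers $x_i$ and $u_i^{1/n_i}$. There are two difficulties. The first is that the polynomial has the same degree in all the $x_i$, so Roth's lemma does not apply. We prove a substitute in which invariance under roots of unity does the work of rapidly decreasing degrees. The second is that the $u_i$ may satisfy algebraic relations of small height, which can force us to differentiate many times. We show that these derivatives cost almost nothing if they are taken with respect to the unknowns $a_i$.

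\subsection{Known results on the size of the exponent}

B\'erczes, Evertse and Gy\H{o}ry \cite{BEG} give a form of the Schinzel--Tijdeman theorem that is polynomial in the height of $f$. Sharper bounds for Lebesgue--Nagell equations come from linear forms in two logarithms, as in Bugeaud \cite{Bu}. For squarefree $D>1$ that is not a square modulo $8$, Lombardo \cite[\S2.2]{Lo} records the bound $O(D^{1+\varepsilon})$ for prime exponents. For squarefree $D<0$ and odd $b$, the primitive divisor theorem \cite{BHV} forces a large prime exponent to divide the class number. These arguments involve the class number or the regulator of $\Q(\sqrt D)$, whose product is typically $|D|^{1/2+o(1)}$. We know of no earlier bound for almost all $D$, or for almost all quadratic $f$, that is below the square root of the discriminant by a power.

Several of our ingredients come from earlier work. Auxiliary polynomials invariant under roots of unity were used by Bombieri \cite{Bo} in his equivariant Thue--Siegel principle. The use of many variables goes back to Roth \cite{Ro}, and the law of large numbers for filtrations to Faltings and W\"ustholz \cite{FW}. Our zero estimate begins as the proof of Faltings' product theorem \cite{Fa} does. The subdivision into short intervals, and the count of monomials behind the exponent $9/16$, are modelled on the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}. A pigeonhole argument on the fractional powers of a single solution appears in Pasten's recent work on the $abc$ conjecture \cite{Pa}, which builds on ideas of R.~Zhang.

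\subsection{Structure of the paper}

Section~\ref{sec:points} attaches the numbers $x$ to a solution and shows how to extract nondegenerate subfamilies. Section~\ref{sec:zero} proves the zero estimate and does not depend on \eqref{eq:main}. In Section~\ref{sec:aux} we construct the auxiliary polynomial and exclude clusters by comparing an arithmetic lower bound with an analytic upper bound. The three theorems are deduced in Section~\ref{sec:app}.

\paragraph{Conventions.}
We view $\Qb$ inside $\mathbb C$ and fix a square root of every integer. Fractional powers of numbers close to $1$ are principal values. We write $h$ for the absolute logarithmic height. Liouville's inequality says that $\log|\alpha-1|\ge-[\Q(\alpha):\Q](h(\alpha)+\log2)$ for algebraic $\alpha\ne1$. For a Laurent polynomial $P$, we let $\|P\|$ be the sum of the absolute values of its coefficients. Bold letters denote $r$-tuples, with norms $|\cdot|_1$ and $|\cdot|_\infty$.

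\section{Points attached to solutions of Equation~\eqref{eq:main}}\label{sec:points}

Throughout this section $\kappa\ge10$ and $M\ge 2^{10}$.

\subsection{An almost perfect power close to $1$}

For a large solution, let $K=\Q(\sqrt D)$ have discriminant $\Delta_K$, and denote its nontrivial automorphism by a bar. Set
\[
\beta=a+\sqrt D,\qquad u=\beta/\bar\beta,\qquad L=\log(a/M),\qquad z(t)=\frac{t+\sqrt D}{t-\sqrt D}.
\]
Thus $u=z(a)$ and $L\ge(\kappa-1)\log M$. For complex $t$ with $|t-a|\le a/2$ we have
\begin{equation}\label{eq:z}
|z(t)-1|\le 8\sqrt M/a\le \tfrac14e^{-L}.
\end{equation}
We also have
\begin{equation}\label{eq:sizes}
n\le 4L,\qquad L/2\le h(u)\le 3L.
\end{equation}
Indeed, $|b|\ge2$ gives $2^n\le 2a^2$. The lower bound for $h(u)$ follows from \eqref{eq:z} and Liouville's inequality, and the upper bound from $h(u)\le2h(\beta)\le2\log(2a)$.

\begin{lemma}\label{lem:factor}
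There are fractional ideals $\mathfrak u,\mathfrak c$ of $K$ such that $(u)=\mathfrak u^n\mathfrak c$, $\mathfrak u\bar{\mathfrak u}=(1)$, and both $4cD\,\mathfrak c$ and $4cD\,\mathfrak c^{-1}$ are integral.
\end{lemma}

\begin{proof}
Let $\mathfrak l$ be a prime of $K$, above $\ell$, with $v_{\mathfrak l}(u)>0$. Since $u\bar u=1$, we have $v_{\bar{\mathfrak l}}(u)=-v_{\mathfrak l}(u)$, so $\ell$ splits. Moreover $v_{\mathfrak l}(\bar\beta)=v_{\mathfrak l}(\beta-\bar\beta)=\frac12v_\ell(4D)$. From $\beta\bar\beta=cb^n$ we get
\[
v_{\mathfrak l}(u)=n\,v_\ell(b)+v_\ell(c)-v_\ell(4D).
\]
Take $\mathfrak u=\prod(\mathfrak l/\bar{\mathfrak l})^{v_\ell(b)}$, the product being over these primes $\mathfrak l$.
\end{proof}

\subsection{Marked solutions}

A \emph{marked solution} is a large solution together with an integer $1\le j\le n$. We write $\omega=j/n$. The ideal $\mathfrak u^{-j}$ has norm $1$, so Minkowski's theorem gives a nonzero $A\in\mathfrak u^{-j}$ with $|A|,|\bar A|\le|\Delta_K|^{1/4}$. Fix such an $A$ and put
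\[
m=A\bar A,\qquad x=\frac{A}{\sqrt m}\,u^{\omega},\qquad y=u^{1/n},\qquad \mu=\tfrac14\log M+2 .
\]

\begin{lemma}\label{lem:x}
The number $m$ is a nonzero integer with $|m|\le|\Delta_K|^{1/2}$. The two numbers $\sqrt m\,x^{\pm1}$ have absolute value at most $e^\mu$, and they become algebraic integers after multiplication by $|4cD|^{\omega}$. Either $|x|=1$ or $x^2$ is real.
\end{lemma}

\begin{proof}
We have $\bar A\in\mathfrak u^j$, which gives the first claim. Next, $\sqrt m\,x=Au^\omega$ and $\sqrt m/x=\bar Au^{-\omega}$. These have absolute value at most $2(4M)^{1/4}\le e^\mu$, and their $n$-th powers lie in $\mathfrak c^{j}$ and $\mathfrak c^{-j}$ respectively. Finally, if $D<0$ then $|u|=1$ and $|A|^2=m$, while if $D>0$ then $A$ and $u^\omega$ are real.
\end{proof}

\subsection{Solutions in general position}

When several marked solutions are considered, we give their data a subscript.

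\begin{definition}\label{def:gp}
Let $r,C$ be positive integers. We say that $r$ marked solutions are in \emph{$C$-general position} if one of the following holds.
\begin{enumerate}
\item[(a)] For every nonzero $\vv e\in\Z^r$ with $|\vv e|_\infty\le C$ we have $h(\vv u^{\vv e})>\frac1{100}\max\{L_i:e_i\ne0\}$.
\item[(b)] They have the same underlying solution, and $|\sum_i k_ij_i|>C\log M$ for every nonzero $\vv k\in\Z^r$ with $|\vv k|_\infty\le C^2$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:gp}
Consider a finite set of marked solutions in which members with the same $u$ have the same underlying solution. If no $r$ members are in $C$-general position, then the set has $O_{r,C}(\log M)$ elements.
\end{lemma}

\begin{proof}
We first bound the number of values of $u$. List them by increasing $L$, and select $u_1,u_2,\dots$ greedily. Once $u_1,\dots,u_{k-1}$ are chosen, call a later value $u$ \emph{bad} if
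\[
h(u_1^{e_1}\cdots u_{k-1}^{e_{k-1}}u^{e_k})\le L/100
\]
for some $e_1,\dots,e_k\in[-C,C]\cap\Z$ with $e_k\ne0$.

Suppose that $u\ne u'$ are bad for the same exponents, with $L\le L'$. Then $h(u/u')\le L'/50$. By \eqref{eq:sizes} we have $L'/2\le 3L+L'/50$, so $L'\le 25L/4$ and $h(u/u')\le L/8$. On the other hand, \eqref{eq:z} gives $|u/u'-1|\le e^{-L}$. Since $u/u'$ has degree at most $4$, this contradicts Liouville's inequality.

So at most $(2C+1)^r$ values are bad at each stage. Choosing the first later value that is not bad, we reach case (a) unless there are $O_{r,C}(1)$ values of $u$.

For a fixed solution, we select $j_1,j_2,\dots$ greedily. To reach case (b), each new $j$ need only avoid $(2C^2+1)^r$ intervals of length at most $2C\log M$. Hence each solution occurs with $O_{r,C}(\log M)$ markings.
\end{proof}

\section{A zero estimate}\label{sec:zero}

\subsection{Degrees and heights of isolated zeros}

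Let $k$ be a number field, or a function field in one variable over a field of characteristic zero. Give its places $v$ weights $n_v$ satisfying the product formula, and let $h$ be the resulting height on $\bar k$. For a nonzero Laurent polynomial $F$ over $k$, put $\ell(F)=\sum_v n_v\log\|F\|_v$. Here $\|F\|_v$ is the sum of the $v$-adic absolute values of the coefficients if $v$ is archimedean, and their maximum otherwise.

\begin{theorem}[Bernstein--Kushnirenko; Mart\'inez--Sombra \cite{MS}]\label{thm:BK}
Let $F_1,\dots,F_N\in k[T_1^{\pm1},\dots,T_N^{\pm1}]$ be nonzero, with all exponents of $T_i$ in $[-d_i,d_i]$. Summing over their isolated common zeros $\zeta\in(\bar k^\times)^N$, we have
\[
\sum_\zeta \operatorname{mult}(\zeta)\le N!\,2^Nd_1\cdots d_N,\qquad
\sum_\zeta \operatorname{mult}(\zeta)\,h(\zeta_i)\le N!\,2^{N}\frac{d_1\cdots d_N}{d_i}\max_{s}\ell(F_s).
\]
\end{theorem}

The second inequality is the mixed volume bound stated after \cite[Theorem~1.1]{MS}, applied to the canonical height of one coordinate.

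\subsection{Polynomials invariant under roots of unity}

Fix positive integers $r,d$, and $n_i,j_i,\delta_i$ for $1\le i\le r$. Put $\omega_i=j_i/n_i$. A Laurent polynomial in $\vv X,\vv Y$ is \emph{admissible} if each of its monomials $\vv X^{\vv e}\vv Y^{\vv l}$ satisfies
\[
|e_i|\le d,\qquad |l_i|\le n_i\delta_i,\qquad e_ij_i+l_i\equiv0\pmod{n_i}\qquad(1\le i\le r).
\]
Admissible polynomials are invariant under the group $\Gamma$ of substitutions $(X_i,Y_i)\mapsto(\zeta_i^{j_i}X_i,\zeta_iY_i)$ with $\zeta_i^{n_i}=1$. The quotient $\Gm^{2r}/\Gamma$ is a torus with coordinates
\[
W_i=X_iY_i^{-j_i},\qquad z_i=Y_i^{n_i}.
\]

Let $\partial^{\vv p,\vv q}$ be the operator that multiplies $\vv X^{\vv e}\vv Y^{\vv l}$ by $\prod_i\binom{e_i}{p_i}\binom{l_i}{q_i}$. It preserves admissibility and integrality. The numbers $\partial^{\vv p,\vv q}F(\vv x,\vv y)$ are the Taylor coefficients of $F$ in the variables $X_i/x_i-1$ and $Y_i/y_i-1$. The \emph{weight} of $\partial^{\vv p,\vv q}$ is $|\vv p|_1/d+\sum_iq_i/\delta_i$. The \emph{index} of $F$ at a point is the least weight of a derivative that does not vanish there. Note that $q_i$ is compared with $\delta_i$, and not with the much larger degree $n_i\delta_i$.

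\begin{proposition}\label{prop:zero}
For $r\ge1$ and $0<\eta<1$ there is an effectively computable positive integer $C=C(r,\eta)$ with the following property. Let $F$ be admissible with integer coefficients, and let $(\vv x,\vv y)\in\Gm^{2r}(\Qb)$. Suppose that $F$ has index at least $\eta$ at $(\vv x,\vv y)$ and that $F(\vv X,\vv y)$ is not identically zero. Put
\[
u_i=y_i^{n_i},\qquad \cL=\log\|F\|+d+\sum_i\delta_i\log(2n_i).
\]
Then there are a nonzero vector $\vv e$ and a set $\cV$ of vectors, all in $\Z^r\cap[-C,C]^r$, such that:
\begin{enumerate}
\item[(i)] $\operatorname{dist}\bigl(\sum_ie_iv_i\omega_i,\Z\bigr)\le C\max_i\delta_i/d$ for every $\vv v\in\cV$;
\item[(ii)] $h(\vv u^{\vv k})\le C\cL\sum_i|k_i|/\delta_i$ for every $\vv k\in\Z^r$ orthogonal to all of $\cV$.
\end{enumerate}
\end{proposition}

\begin{proof}
Implied constants depend only on $r$ and $\eta$.

\emph{Step 1: a subvariety of high multiplicity.}
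Put $\theta=\eta/(2r+1)$. For $0\le s\le 2r$, let $Z_s\subsetneq\Gm^{2r}$ be the common zero set of the derivatives of $F$ of weight at most $s\theta$. These sets are $\Gamma$-stable, decrease with $s$, and contain $(\vv x,\vv y)$. Two consecutive ones have the same dimension at that point. So for some $s$ there is a common irreducible component $Z\ni(\vv x,\vv y)$ of $Z_s$ and $Z_{s+1}$.

Let $\cF$ be the set of derivatives defining $Z_s$. A derivative of a derivative is a linear combination of derivatives whose weight is at most the sum of the two weights. Hence every member of $\cF$ has index greater than $\theta$ at every point of $\Gamma Z$. Also $\log\|F'\|\ll\cL$ for $F'\in\cF$.

Let $N$ be the codimension of $Z$. There are integer linear combinations $F_1,\dots,F_N$ of $\cF$ such that $Z$ is a component of their zero set and $\log\|F_i\|\ll\cL$. Indeed, choose each $F_i$ so that it vanishes on none of the components of $\{F_1=\dots=F_{i-1}=0\}$ containing $Z$. By B\'ezout's theorem this means avoiding $e^{O(\cL)}$ proper linear subspaces, which is possible with coefficients of size $e^{O(\cL)}$. By invariance, every $\Gamma$-translate of $Z$ is a component of the same zero set.

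\emph{Step 2: degrees.}
Regard all coordinates as functions on $Z$, and put $E=\Qb(z_1,\dots,z_r)$. Call a pair $(S,R)$ of subsets of $\{1,\dots,r\}$ a \emph{base} if $\vv z_S=(z_i)_{i\in S}$ is a transcendence basis of $E$ and $\vv W_R$ is one of $E(\vv W)/E$. Then $N=2r-|S|-|R|$. Put
\[
\nu=[E:\Qb(\vv z_S)]\,[E(\vv W):E(\vv W_R)].
\]
Cut $\Gm^{2r}$ by giving $\vv Y_S$ and $\vv X_R$ general values. The slice meets $\Gamma Z$ in $\nu\prod_{i\notin S}n_i$ points. To see this, choose in turn the remaining $z_i$, then the remaining $Y_i$ (which determines $\vv W_R$), and then the remaining $W_i$.

Each of these points is an isolated zero of $F_1,\dots,F_N$ on the slice. Its multiplicity is at least the number of Taylor monomials of weight at most $\theta$ in the $N$ free variables, and therefore at least
\begin{equation}\label{eq:mult}
\frac{\theta^N}{N!}\,d^{\,r-|R|}\prod_{i\notin S}\delta_i .
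\end{equation}
The first inequality of Theorem~\ref{thm:BK} bounds the sum of the multiplicities by $N!\,2^Nd^{\,r-|R|}\prod_{i\notin S}n_i\delta_i$. Hence
\begin{equation}\label{eq:nu}
\nu\ll1\quad\text{for every base.}
\end{equation}

\emph{Step 3: the set $\cV$, and the proof of (ii).}
Fix a base $(S,R)$. For $\iota\in S$, view $E$ as a function field in one variable over $E_\iota=\Qb(z_i:i\in S,\ i\ne\iota)$. Normalise its valuations $v$ to have value group $\Z$. The height of $g\in E^\times$ is
\[
h_\iota(g)=\tfrac12\sum_v\deg(v)\,|v(g)|.
\]
This equals $[E:E_\iota(g)]$ if $g$ is transcendental over $E_\iota$, and $0$ otherwise. By \eqref{eq:nu}, applied with $\iota$ replaced by $i$ in $S$, we have $h_\iota(z_i)\ll1$ for all $i$. Let $\cV$ be the set of all vectors $(v(z_1),\dots,v(z_r))$, as $\iota$ and $v$ vary. Their entries are $O(1)$.

Suppose that $\vv k$ is orthogonal to $\cV$. Then $\vv z^{\vv k}$ is algebraic over every $E_\iota$, so it is killed by every $\partial/\partial z_\iota$ and is constant. This also holds when $S$ is empty. Thus $\vv z^{\vv k}=\vv u^{\vv k}$ on all of $\Gamma Z$.

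Roots of unity are Zariski dense, so we may take the general values in Step 2 to be roots of unity. The restricted polynomials then satisfy $\ell(F_i)\ll\cL$. For $i\notin S$, the second inequality of Theorem~\ref{thm:BK} and \eqref{eq:mult} show that the average of $h(Y_i)$ over the points of $\Gamma Z$ in the slice is $O(\cL/(n_i\delta_i))$. So the average of $h(z_i)$ is $O(\cL/\delta_i)$. For $i\in S$ it is zero. Averaging the inequality $h(\vv u^{\vv k})\le\sum_i|k_i|h(z_i)$ gives (ii).

\emph{Step 4: the vector $\vv e$, and the proof of (i).}
If $R=\{1,\dots,r\}$, then $\Gamma Z$ contains $\Gm^r\times\{\vv y\}$, contrary to the hypothesis on $F$. So we can choose $o\notin R$. Let $G$ be the irreducible polynomial over $E$ that relates $\vv W_R$ and $W_o$. If $G$ involves $W_i$, then $(S,(R\cup\{o\})\setminus\{i\})$ is a base, so the degree of $G$ in $W_i$ is $O(1)$ by \eqref{eq:nu}. Since the $W_i$ are nonzero, $G$ has two distinct terms $g\vv W^{\vv a}$ and $g'\vv W^{\vv a'}$. We take $\vv e=\vv a-\vv a'$.

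Fix $\iota\in S$. The functions $\vv X_R$ are algebraically independent over $E(\vv Y)$. We adjoin them to the constants, so that $k=E(\vv Y,\vv X_R)$ is a function field in one variable over $E_\iota(\vv X_R)$, with height extending $h_\iota$. View the members of $\cF$ as Laurent polynomials over $k$ in the $N'=r-|R|$ variables $X_i$, $i\notin R$. Every nonzero $\Qb$-linear combination of them satisfies
\[
\ell\le 2\sum_in_i\delta_i\,h_\iota(Y_i)=2\sum_i\delta_i\,h_\iota(z_i)\ll\max_i\delta_i .
\]

Let $\tilde G$ be the polynomial in $\vv X_R,X_o$ obtained from $G$ by substituting $W_i=X_iY_i^{-j_i}$. Let $\xi\in\bar k$ be one of its roots in $X_o$. It corresponds to a conjugate of $W_o$ over $E(\vv W_R)$. So $\xi$ is the $X_o$-coordinate of a generic point of a component of $\Gamma Z$, with the given $\vv Y$ and $\vv X_R$. That component is a component of $Z_s$, so the point is an isolated zero of $\cF$ over $\bar k$. It is therefore an isolated zero of $N'$ general linear combinations of $\cF$, with multiplicity at least $(\theta d)^{N'}/N'!$. Theorem~\ref{thm:BK} gives
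\[
h_\iota(\xi)\ll\max_i\delta_i/d .
\]

The coefficients of $\tilde G$ with respect to $X_o$ are coprime polynomials in $\vv X_R$. By Gauss's lemma, the projective height of the vector of all coefficients of $\tilde G$ is therefore the sum of the heights of its $O(1)$ roots. The ratio of two of these coefficients is $\phi=(g/g')\prod_iY_i^{-e_ij_i}$. Hence
\[
\tfrac12\sum_v\deg(v)\,\Bigl|v(g/g')-\sum_ie_i\omega_i\,v(z_i)\Bigr|=h_\iota(\phi)\ll\max_i\delta_i/d ,
\]
the sum being over the valuations of $E/E_\iota$. Since each $v(g/g')$ is an integer, (i) follows.
\end{proof}

\section{The auxiliary polynomial}\label{sec:aux}

\subsection{Choice of parameters}

Fix $0<\varepsilon\le1$ and set
\[
\eta=\frac{\varepsilon}{100},\qquad s=\Bigl\lfloor\frac3\eta\Bigr\rfloor+1,\qquad r=\Bigl\lceil\frac{2s}{\eta^2}\Bigr\rceil,\qquad C=C(r,\eta),
\]
\[
\omega_0=\frac1{4rC^2},\qquad I=[\omega_0,\omega_0+\omega_0^2],\qquad \kappa=\frac2{\omega_0^2},\qquad \lambda=\Bigl(\frac94+\varepsilon\Bigr)\mu .
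\]
Implied constants in this section depend only on $\varepsilon$. We take $M$ large in terms of $\varepsilon$, so that in particular $\frac9{16}\log M\le\lambda\le\log M$.

\begin{proposition}\label{prop:cluster}
There do not exist $r$ marked solutions in $C$-general position such that, for all $i$,
\begin{equation}\label{eq:cluster}
\omega_i\in I,\qquad m_i=m_1,\qquad |x_i/x_1-1|\le\tfrac1{16}e^{-\lambda}.
\end{equation}
\end{proposition}

For the rest of the section we suppose that such marked solutions exist, and we write $m=m_1$. Let $d$ be an integer that is sufficiently large in terms of all the preceding data, including the solutions. The symbol $o(1)$ refers to $d\to\infty$. Put
\[
\delta_i=\Bigl\lceil\frac{\lambda d}{9L_i}\Bigr\rceil,\qquad T=\frac23\lambda d .
\]
From $L_i\ge(\kappa-1)\log M$ and $n_i\le4L_i$ we obtain
\begin{equation}\label{eq:delta}
\delta_i\le\frac{\lambda d}{8L_i},\qquad \delta_i\log(4a_i^2)\le\frac29(1+\eta)\lambda d,\qquad d+\sum_i\delta_i\log(2n_i)\ll d\log\log M.
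\end{equation}

\subsection{Construction}

We call $\lambda|\vv p|_1+\sum_iL_iq_i$ the \emph{order} of $(\vv p,\vv q)$. The order of a polynomial at a point is the least order of a derivative that does not vanish there.

\begin{lemma}\label{lem:P}
There are an integer $U\le(\frac12+\eta)rd+1$ and a nonzero admissible polynomial $P$ with integer coefficients such that:
\begin{enumerate}
\item[(1)] $P$ is invariant under each inversion $(X_i,Y_i)\mapsto(X_i^{-1},Y_i^{-1})$;
\item[(2)] every monomial $\vv X^{\vv e}\vv Y^{\vv l}$ of $P$ has $|\vv e|_1\le U$ and $|\vv e|_1\equiv U\pmod 2$;
\item[(3)] $P$ has order at least $(\frac23-2\eta)rT$ at $(\xi,\dots,\xi;1,\dots,1)$ for every $\xi\in\mathbb C^\times$;
\item[(4)] $\log\|P\|\ll d\log\log M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Chebyshev's inequality in the following form. The average of $r$ independent random variables with values in $[0,1]$ differs from its mean by at least $\eta-o(1)$ with probability at most $1/(4r\eta^2)+o(1)\le 1/(8s)+o(1)$.

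Let $V_i$ be the $\Q$-space with basis the admissible sums $X_i^eY_i^l+X_i^{-e}Y_i^{-l}$, and let $V=V_1\otimes\dots\otimes V_r$. We have
\[
\dim V_i\sim2d\delta_i\sim\frac{T^2}{2\lambda L_i}.
\]
The mean of $|e|/d$ over this basis is $\frac12+o(1)$. So at least two thirds of the products of basis vectors have $|\vv e|_1\le(\frac12+\eta)rd$. Choosing the more frequent parity, we find $U$ such that at least $\frac13\dim V$ of these products satisfy (2). We look for $P$ in their span.

Fix $\xi\in\{1,\dots,s\}$ and take another basis of $V_i$, adapted to the filtration by order at $(\xi,1)$. For $0\le\sigma\le T$, the number of its vectors of order less than $\sigma$ is at most
\[
\#\{(p,q)\in\Z_{\ge0}^2:\lambda p+L_iq<\sigma\}=\Bigl(\frac{\sigma^2}{T^2}+o(1)\Bigr)\dim V_i .
\]
Hence the mean of $\min(\mathrm{order}/T,1)$ over this basis is at least $\int_0^1(1-\sigma^2)\,d\sigma-o(1)=\frac23-o(1)$. Orders add under products. So the elements of $V$ of order at least $(\frac23-\eta)rT$ at $(\xi,\dots,\xi;1,\dots,1)$ form a subspace of codimension at most $(1/(8s)+o(1))\dim V$.

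We impose this condition for all $\xi\in\{1,\dots,s\}$. The resulting linear system has rank at most $\frac16\dim V$. Its equations are
\[
\xi^{rd}\,\partial^{\vv p,\vv q}P(\xi,\dots,\xi;1,\dots,1)=0
\]
for certain $\vv p,\vv q$ with $p_i\le rd$ and $q_i\le 6r\delta_i$. By \eqref{eq:delta}, their coefficients are integers of size $\exp(O(d\log\log M))$. Siegel's lemma, applied to a maximal independent subset of the equations, gives a nonzero solution $P$ satisfying (1), (2) and (4).

To prove (3), let $(\vv p,\vv q)$ have order less than $(\frac23-2\eta)rT$. As a function of $\xi$, the expression $\xi^{rd}\partial^{\vv p,\vv q}P(\xi,\dots,\xi;1,\dots,1)$ is a polynomial of degree at most $2rd$. At each of $\xi=1,\dots,s$ it has a zero of multiplicity at least $\eta rT/\lambda=\frac23\eta rd$. Since $s>3/\eta$, it vanishes identically.
\end{proof}

\subsection{A nonzero Taylor coefficient}

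We now replace $Y_i$ by a variable $t_i$ close to $a_i$. Let $z_i(t)$ be the function of Section~\ref{sec:points} for the $i$-th solution, and put
\[
\Phi(\vv X,\vv t)=(\sqrt m)^{U}\prod_i(t_i^2-D_i)^{\delta_i}\cdot P\bigl(\vv X,z_1(t_1)^{1/n_1},\dots,z_r(t_r)^{1/n_r}\bigr).
\]
In an admissible monomial, the fractional part of $l_i/n_i$ is $\{-e_i\omega_i\}$, and its integer part lies in $[-\delta_i,\delta_i]$. Therefore
\begin{equation}\label{eq:Phi}
\Phi(\vv X,\vv t)=\sum_{\vv e}(\sqrt m)^U\,\vv X^{\vv e}\,g_{\vv e}(\vv t)\prod_iz_i(t_i)^{\{-e_i\omega_i\}},
\end{equation}
where $g_{\vv e}$ is a polynomial with algebraic integer coefficients, of degree at most $2\delta_i$ in $t_i$.

Give $(\vv t-\vv a)^{\vv q}$ the weight $\sum_iq_i/\delta_i$, where $\vv a=(a_1,\dots,a_r)$. Let $\rho$ be the least weight of a nonzero term in the Taylor expansion at $\vv a$ of any of the $g_{\vv e}$. Then $\rho\le2r$. We make no claim that $\rho$ is small.

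\begin{lemma}\label{lem:nonzero}
There are $\vv p,\vv q$ with $|\vv p|_1<\eta d$ and $\sum_iq_i/\delta_i<\rho+\eta$ such that the coefficient $\gamma$ of $\vv w^{\vv p}(\vv t-\vv a)^{\vv q}$ in $\Phi\bigl(x_1(1+w_1),\dots,x_r(1+w_r),\vv t\bigr)$ is nonzero.
\end{lemma}

\begin{proof}
Each map $t_i\mapsto z_i(t_i)^{1/n_i}$ is a local isomorphism taking $a_i$ to $y_i$. Such changes of variable do not affect the least weight in a Taylor series, and neither does multiplication by a nonvanishing function. By \eqref{eq:Phi}, there is therefore a derivative $F=\partial^{\vv 0,\vv q_0}P$ of weight $\rho$ with $F(\vv X,\vv y)\ne0$. For the same reason, it suffices to show that $F$ has index less than $\eta$ at $(\vv x,\vv y)$.

Suppose otherwise, and take $\vv e$ and $\cV$ from Proposition~\ref{prop:zero}. By \eqref{eq:delta} and $\rho\le2r$ we have $\cL\ll d\log\log M$. So part (ii) gives
\begin{equation}\label{eq:ii}
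h(\vv u^{\vv k})\ll\frac{\log\log M}{\log M}\sum_i|k_i|L_i\qquad\text{for $\vv k$ orthogonal to $\cV$.}
\end{equation}
For $\vv v\in\cV$ we have $|\sum_ie_iv_i\omega_i|\le2rC^2\omega_0=\frac12$. So part (i) gives
\begin{equation}\label{eq:i}
\Bigl|\sum_ie_iv_i\omega_i\Bigr|\le\frac{C\lambda}{8\min_iL_i}.
\end{equation}

Suppose that we are in case (a) of Definition~\ref{def:gp}. The right side of \eqref{eq:i} is at most $C/(8(\kappa-1))<\omega_0/2$. The sum on the left differs from $\omega_0\sum_ie_iv_i$ by at most $rC^2\omega_0^2=\omega_0/4$. Hence the integer $\sum_ie_iv_i$ is zero. So $\vv e$ is orthogonal to $\cV$, and \eqref{eq:ii} contradicts (a).

In case (b), multiply \eqref{eq:i} by the common exponent $n\le4L$. We get $|\sum_ie_iv_ij_i|\le C\log M$, so $e_iv_i=0$ for all $i$ and all $\vv v\in\cV$. Choose $i$ with $e_i\ne0$. The $i$-th unit vector is orthogonal to $\cV$, and \eqref{eq:ii} contradicts $h(u_i)\ge L_i/2$.
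\end{proof}

\subsection{Arithmetic lower bound}

\begin{lemma}\label{lem:lower}
Some Galois conjugate $\gamma'$ of $\gamma$ satisfies $\log|\gamma'|\ge-\eta\lambda rd$.
\end{lemma}

\begin{proof}
We compute $\gamma$ from \eqref{eq:Phi} by Leibniz's rule. The Taylor coefficients of $g_{\vv e}$ at $\vv a$ are algebraic integers, and those of weight less than $\rho$ vanish. Since $\vv q$ has weight less than $\rho+\eta$, in each nonzero term the factor $z_i(t_i)^{\{-e_i\omega_i\}}$ is differentiated fewer than $\eta\delta_i$ times.

Drop the subscript $i$, and let $\vartheta\in[0,1)\cap\frac1n\Z$. The $k$-th Taylor coefficient of $z(t)^\vartheta$ at $a$ is
\[
u^\vartheta\sum_{k'+k''=k}\binom{\vartheta}{k'}\binom{-\vartheta}{k''}\beta^{-k'}\bar\beta^{-k''}.
\]
Here $\bar\beta u^\vartheta$ is an algebraic integer, and $n^{2k'}\binom{\pm\vartheta}{k'}\in\Z$. So this coefficient becomes integral after multiplication by $(n^2(a^2-D))^{k+1}$.

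By Lemma~\ref{lem:P}(2), we also have
\[
(\sqrt m)^U\vv x^{\vv e}=m^{(U-|\vv e|_1)/2}\prod_i\bigl(\sqrt m\,x_i^{\pm1}\bigr)^{|e_i|},
\]
where the exponent of $m$ is a nonnegative integer. By Lemma~\ref{lem:x}, it follows that $Q\gamma$ is an algebraic integer, where
\[
Q=\prod_i\bigl(n_i^2(a_i^2-D_i)\bigr)^{\lfloor\eta\delta_i\rfloor+1}\,|4c_iD_i|^{\lceil\omega_id\rceil}\in\Z_{>0}.
\]
Using \eqref{eq:delta} and $\omega_i\le2\omega_0\le\eta^2$, we find
\[
\log Q\le\Bigl(\tfrac29\eta(1+\eta)\lambda+\eta^2\log(4M^2)\Bigr)rd+O(d\log\log M)\le\eta\lambda rd .
\]
Finally, the nonzero algebraic integer $Q\gamma$ has a conjugate of absolute value at least $1$.
\end{proof}

\subsection{Analytic upper bound}

The symmetry of $P$ allows us to estimate all conjugates of $\gamma$ at once. For a single quadratic field, a symmetry of the same kind is exploited in \cite[\S4]{Lo}.

\begin{lemma}\label{lem:conj}
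Every conjugate of $\gamma$ is the coefficient of $\vv w^{\vv p}(\vv t-\vv a)^{\vv q}$ in
\[
\Phi\bigl(x_1(1+w_1)^{\pm1},\dots,x_r(1+w_r)^{\pm1},\vv t\bigr)
\]
for some choice of signs.
\end{lemma}

\begin{proof}
A monomial $\vv X^{\vv e}\vv Y^{\vv l}$ of $P$ contributes to $\gamma$ its coefficient times $\prod_i\binom{e_i}{p_i}$ times
\[
B(\vv e,\vv l)=m^{(U-\sum_i e_i)/2}\prod_iA_i^{e_i}\,u_i^{(e_ij_i+l_i)/n_i}\,R_i(l_i).
\]
Here $R_i(l)\in K_i$ is the $q_i$-th Taylor coefficient of $(t^2-D_i)^{\delta_i}(z_i(t)/u_i)^{l/n_i}$ at $a_i$, and all the exponents in the display are integers. The nontrivial automorphism of $K_i$ sends $A_i$, $u_i$, $R_i(l)$ to $m/A_i$, $1/u_i$, $R_i(-l)$. So an automorphism of $\Qb$ acts on $B(\vv e,\vv l)$ by changing the sign of $(e_i,l_i)$ for those $i$ for which it is nontrivial on $K_i$. By Lemma~\ref{lem:P}(1), its effect on $\gamma$ is to replace $\binom{e_i}{p_i}$ by $\binom{-e_i}{p_i}$ for these $i$.
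\end{proof}

\begin{lemma}\label{lem:upper}
Every conjugate $\gamma'$ of $\gamma$ satisfies $\log|\gamma'|\le\bigl(\frac12\mu-\frac29\lambda+4\eta\lambda\bigr)rd$.
\end{lemma}

\begin{proof}
Consider the function
\[
\Psi(\boldsymbol\sigma,\boldsymbol\tau)=(\sqrt m)^UP\bigl(x_1(1+\sigma_1),\dots,x_1(1+\sigma_r);(1+\tau_1)^{1/n_1},\dots,(1+\tau_r)^{1/n_r}\bigr).
\]
By Lemmas~\ref{lem:x} and~\ref{lem:P}(2), on the polydisc $|\sigma_i|,|\tau_i|\le\frac12$ it is bounded by
\[
B_0=\|P\|\,e^{U\mu}\,2^{rd+\sum_i\delta_i}.
\]
By Lemma~\ref{lem:P}(3), its Taylor series has only terms of order at least $(\frac23-2\eta)rT$. We apply Cauchy's estimates to the coefficients and sum the series. This gives
\[
|\Psi|\le4^rB_0\,e^{-(\frac23-2\eta)rT}\qquad\text{for }|\sigma_i|\le\tfrac14e^{-\lambda},\ |\tau_i|\le\tfrac14e^{-L_i}.
\]

Now let $|w_i|\le\frac1{16}e^{-\lambda}$ and $|t_i-a_i|\le a_i/2$. By \eqref{eq:cluster} and \eqref{eq:z}, we can write $x_i(1+w_i)^{\pm1}=x_1(1+\sigma_i)$ and $z_i(t_i)=1+\tau_i$ with $(\boldsymbol\sigma,\boldsymbol\tau)$ in the smaller polydisc. Also $|t_i^2-D_i|\le4a_i^2$. Since $a_i/2\ge1$, Lemma~\ref{lem:conj} and Cauchy's estimate give
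\[
|\gamma'|\le(16e^\lambda)^{\eta d}\,\prod_i(4a_i^2)^{\delta_i}\cdot4^rB_0\,e^{-(\frac23-2\eta)rT}.
\]
By \eqref{eq:delta} and Lemma~\ref{lem:P}(4),
\[
\frac{\log|\gamma'|}{rd}\le\eta\lambda+\frac29(1+\eta)\lambda+\Bigl(\frac12+\eta\Bigr)\mu-\Bigl(\frac49-\frac43\eta\Bigr)\lambda+O(\log\log M).
\]
As $\mu\le\frac49\lambda$, the terms involving $\eta$ add up to at most $3\eta\lambda$. The error term is at most $\eta\lambda$ for large $M$.
\end{proof}

\subsection{Comparison of the two bounds}

\begin{proof}[Proof of Proposition~\ref{prop:cluster}]
Lemmas~\ref{lem:lower} and~\ref{lem:upper} give
\[
\tfrac29\varepsilon\mu=\tfrac29\lambda-\tfrac12\mu\le5\eta\lambda\le\tfrac{13}{80}\varepsilon\mu ,
\]
which is false.
\end{proof}

\begin{remark}
The constant $9/4$ in $\lambda$ arises as follows. Suppose that we take $2\delta_iL_i=\tau$ for a free parameter $\tau$. Each solution then contributes a gain of $\frac23\sqrt{2\lambda d\tau}$ from the order of vanishing, and a cost of $\tau+\frac12\mu d$. The difference is largest at $\tau=\frac29\lambda d$, where it equals $(\frac29\lambda-\frac12\mu)d$.
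\end{remark}

\section{Application to families of equations}\label{sec:app}

Implied constants again depend only on $\varepsilon$, which we may assume is at most $1$.

\subsection{Counting large solutions}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Take the parameters of Section~\ref{sec:aux}. We may assume that $\cS$ is finite. For each value of $u$, keep one solution in $\cS$ with the largest $n$, and call the resulting set $\cS'$.

The number $u$ determines $K$ and $a^2/D$. So the solutions in $\cS$ with a given $u$ have $D=D_0k^2$, with a fixed squarefree $D_0$ and distinct positive integers $k\le\sqrt M$. Since $|\Delta_K|\le4|D_0|$, we get
\[
\sum_{\cS}\frac n{\sqrt{|D|}}\ll\log M\sum_{\cS'}\frac n{\sqrt{|\Delta_K|}} .
\]

Mark each solution in $\cS'$ in all possible ways with $\omega\in I$. Because $n\ge\kappa$, there are at least $n\omega_0^2/2$ such markings. Each has $|m|\le\sqrt{|\Delta_K|}\le2\sqrt M$. The last sum is therefore $O(\sum1/|m|)$, where the sum runs over these marked solutions.

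By Lemma~\ref{lem:x}, each $x$ lies on the unit circle, or lies on one of the two axes with $e^{-\mu}\le|x|\le e^\mu$. This set can be covered by $O(e^\lambda\log M)$ pieces in each of which any two elements satisfy $|x/x'-1|\le\frac1{16}e^{-\lambda}$. By Proposition~\ref{prop:cluster} and Lemma~\ref{lem:gp}, only $O(\log M)$ marked solutions have a given $m$ and have $x$ in a given piece. Summing over $m$, we obtain
\[
\sum_{\cS}\frac n{\sqrt{|D|}}\ll e^\lambda(\log M)^4\ll M^{9/16+\varepsilon/2}.\qedhere
\]
\end{proof}

\subsection{The Lebesgue--Nagell equation}

\begin{proof}[Proof of Theorem~\ref{thm:LN}]
The values of $D$ with $n(D)\le(\log M)^2$ contribute $O(M(\log M)^2)$. For each other $D$, choose a solution with exponent $n=n(D)$, $|b|\ge2$ and $a\ge0$. Then $a^2\ge2^n-M$, so for large $M$ this is a large solution with $c=1$. Theorem~\ref{thm:count} bounds the sum of these exponents by $M^{1/2}\cdot M^{9/16+\varepsilon}$.

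For the second assertion, apply the first with $\varepsilon/2$. It shows that only $O(M^{1-\varepsilon/2})$ values of $D$ with $M/2<|D|\le M$ have $n(D)>|D|^{1/16+\varepsilon}$.
\end{proof}

\subsection{Quadratic polynomials}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
Take $\kappa$ from Theorem~\ref{thm:count}, and put $n_0=\lceil\kappa/\varepsilon\rceil$ and $M=5H^2$. We prove the bound $O(H^{17/8+6\varepsilon})$, which suffices. If $f=f_2x^2+f_1x+f_0$ takes the value $b^n$ at the integer $x$, with $n\ge n_0$, then \eqref{eq:main} holds with
\[
a=|2f_2x+f_1|,\qquad c=4f_2,\qquad D=f_1^2-4f_0f_2 .
\]

\emph{Square discriminants.} There are $O(H^2)$ polynomials with $f_0=0$. If $f_0\ne0$ and $D=k^2$, then $f_1\pm k$ are complementary divisors of $4f_0f_2$. By the divisor bound, this case gives $O(H^{2+\varepsilon})$ polynomials.

\emph{Solutions with $a<M^\kappa$.} Here $|b|^n\le2M^{2\kappa}$, so $v=b^n$ takes $O(H^{4\varepsilon}\log H)$ values. Fix $v$. There are $O(H^2)$ polynomials with $f_0=v$. For the others, $x$ divides the nonzero integer $v-f_0=O(H^{4\kappa})$, and $f_1$ is determined by $f_0$, $f_2$ and $x$. By the divisor bound, this case gives $O(H^{2+6\varepsilon})$ polynomials.

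\emph{Large solutions.} Each remaining polynomial gives a large solution. We claim that a triple $(a,c,D)$ arises from $O(H/\sqrt{|D|})$ polynomials. Indeed, $f_2$ is determined, $f_0$ is determined by $f_1$, and
\[
f_1\equiv\pm a\pmod{2f_2},\qquad |f_1^2-D|\le4|f_2|H .
\]
If $|D|\le8|f_2|H$, then $f_1^2\le12|f_2|H$, which leaves $O(\sqrt{H/|f_2|})=O(H/\sqrt{|D|})$ choices. Otherwise $D>0$, and $|f_1|$ lies within $4|f_2|H/\sqrt D$ of $\sqrt D$. This leaves $O(1+H/\sqrt D)$ choices, and the claim follows because $D\le5H^2$.

Now fix $(a,D)$, and let $n(a,D)$ be the largest exponent that occurs with this pair. If $cb^n=c'b'^n$ with $0<|c|,|c'|\le4H$, then the numerator and denominator of $b/b'$ are at most $(4H)^{1/n}$ in absolute value. So each exponent $n\ge n_0$ occurs with $O(H^{2\varepsilon})$ values of $c$, and in all there are $O(n(a,D)H^{2\varepsilon})$ values of $c$. By Theorem~\ref{thm:count}, the number of polynomials in this case is
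\[
\ll H^{1+2\varepsilon}\sum_{(a,D)}\frac{n(a,D)}{\sqrt{|D|}}\ll H^{1+2\varepsilon}M^{9/16+\varepsilon}\ll H^{17/8+4\varepsilon}.\qedhere
\]
\end{proof}

\begin{thebibliography}{BHV01}

\bibitem[BEG13]{BEG} A.~B\'erczes, J.-H.~Evertse and K.~Gy\H{o}ry, Effective results for hyper- and superelliptic equations over number fields, \emph{Publ. Math. Debrecen} 82 (2013); arXiv:1301.7168.

\bibitem[BHV01]{BHV} Yu.~Bilu, G.~Hanrot and P.~M.~Voutier, Existence of primitive divisors of Lucas and Lehmer numbers, \emph{J. Reine Angew. Math.} 539 (2001).

\bibitem[BMS06]{BMS} Y.~Bugeaud, M.~Mignotte and S.~Siksek, Classical and modular approaches to exponential Diophantine equations II. The Lebesgue--Nagell equation, \emph{Compos. Math.} 142 (2006).

\bibitem[Bom93]{Bo} E.~Bombieri, Effective Diophantine approximation on $\mathbb G_m$, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 20 (1993).

\bibitem[BP89]{BP} E.~Bombieri and J.~Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989).

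\bibitem[BS23]{BS} M.~A.~Bennett and S.~Siksek, Differences between perfect powers: the Lebesgue--Nagell equation, \emph{Trans. Amer. Math. Soc.} 376 (2023).

\bibitem[Bug97]{Bu} Y.~Bugeaud, On the Diophantine equation $x^2-p^m=\pm y^n$, \emph{Acta Arith.} 80 (1997).

\bibitem[Fal91]{Fa} G.~Faltings, Diophantine approximation on abelian varieties, \emph{Ann. of Math.} 133 (1991).

\bibitem[FW94]{FW} G.~Faltings and G.~W\"ustholz, Diophantine approximations on projective spaces, \emph{Invent. Math.} 116 (1994).

\bibitem[HB09]{HB} D.~R.~Heath-Brown, Sums and differences of three $k$th powers, \emph{J. Number Theory} 129 (2009).

\bibitem[Lom26]{Lo} D.~Lombardo, Interpolation determinants and the Lebesgue--Nagell equation $a^2-D=b^p$, arXiv:2609.23899 (2026).

\bibitem[MS19]{MS} C.~Mart\'inez and M.~Sombra, An arithmetic Bern\v{s}tein--Ku\v{s}nirenko inequality, \emph{Math. Z.} 291 (2019); arXiv:1609.00509.

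\bibitem[Pas26]{Pa} H.~Pasten, A bound related to the $abc$ conjecture, arXiv:2612.02284 (2026).

\bibitem[Rot55]{Ro} K.~F.~Roth, Rational approximations to algebraic numbers, \emph{Mathematika} 2 (1955).

\bibitem[ST76]{ST} A.~Schinzel and R.~Tijdeman, On the equation $y^m=P(x)$, \emph{Acta Arith.} 31 (1976).

\end{thebibliography}

\end{document}
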